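\documentclass[11pt]{article}

\usepackage{amsfonts,amssymb,amsmath,amsthm,geometry}
\usepackage{times}
\usepackage{hyperref}
\hypersetup{colorlinks,citecolor=red,linkcolor=blue,urlcolor=black}

\def\R{\mathbb R}
\def\pa{\partial}
\def\ve{\varepsilon}
\def\l{\lambda}
\def\tr{\tilde\rho}
\def\tu{\tilde u}
\def\tom{\tilde\omega}
\def\E{\mathcal E}
\def\T{\mathcal T}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Universality of Gravitational Collapse for Cold Gas Clouds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Larson and Penston predicted that a collapsing gas cloud forgets its initial shape and approaches a single self-similar profile. We prove such a statement for large data, for the radial Euler-Poisson system with $p=k\varrho^\gamma$ and $0<\gamma<\gamma_\ast$, where $\gamma_\ast>\frac56$. Every sufficiently cold cloud which starts at rest, with a decreasing density and a nondegenerate maximum, collapses without shocks and then falls onto a point mass. The profile is Penston's pressureless one if $\gamma\le\frac56$, with a logarithmic correction of the scale at $\gamma=\frac56$, and it is of Larson-Penston type if $\gamma>\frac56$. For the remaining $\gamma<\frac43$, including $\gamma=1$, we show that as $k\to0$ the cores of all such clouds converge to one and the same solution, whose final state we leave open.
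\end{abstract}

\section{Polytropic Euler-Poisson system}

A radially symmetric gas in $\R^3$ which moves under its own Newtonian gravity is described by its density $\varrho(t,r)$, its radial velocity $u(t,r)$, and the mass $m(t,r)$ enclosed by the sphere of radius $r$. They solve
\begin{align}
\pa_t\varrho+\Big(\pa_r+\frac2r\Big)(\varrho u)&=0,\label{E:CONT}\\
\varrho\,(\pa_tu+u\pa_ru)+\pa_rp+\varrho\,\frac m{r^2}&=0,\\
m(t,r)&=M(t)+\int_0^r4\pi\sigma^2\varrho(t,\sigma)\,d\sigma,\\
p&=k\varrho^\gamma,\qquad k>0,\quad 0<\gamma<\tfrac43.\label{E:EOS}
\end{align}
Here $M(t)$ is the mass that has already fallen into the origin. It vanishes before the collapse, and afterwards it is fixed by the requirement that $m$ be constant along each fluid shell. The isothermal gas has $\gamma=1$. Exponents $\gamma<1$ model interstellar clouds which cool as they contract, a commonly used value being $\gamma\approx0.7$~\cite{Larson1985,Larson2005}.

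Self-similar solutions which collapse at time $T$ have the form
\begin{equation}\label{E:SS}
\varrho=\tau^{-2}\tr(y),\qquad u=\frac{\ell(\tau)}{\tau}\,\tu(y),\qquad \tau=T-t,\qquad y=\frac r{\ell(\tau)},
\end{equation}
where the scaling invariance of~\eqref{E:CONT}--\eqref{E:EOS} dictates $\ell(\tau)=\sqrt k\,\tau^{2-\gamma}$. We write $\tom:=2-\gamma+\tu/y$ for the relative velocity. A point at which $y^2\tom^2=\gamma\tr^{\gamma-1}$ is called sonic.

\begin{definition}[Profile of Larson-Penston type]\label{D:LP}
The profile of a smooth self-similar solution of~\eqref{E:CONT}--\eqref{E:EOS} is of {\em Larson-Penston (LP) type} if it has exactly one sonic point, $\tr$ is strictly decreasing, $y^{\frac2{2-\gamma}}\tr$ has a positive limit as $y\to\infty$, and $\tom$ increases strictly from $\frac43-\gamma$ to $2-\gamma$.
\end{definition}

For $\gamma=1$ such a profile was found numerically by Larson~\cite{Larson1969} and Penston~\cite{Penston1969}. Its polytropic analogues were computed in~\cite{Yahil,SutoSilk,HaMa}. Penston also found an explicit solution of the {\em dust} system $k=0$, see further~\cite{LyLe}. It has the form~\eqref{E:SS} with $\ell(\tau)$ any positive multiple of $\tau^{7/6}$, and with the {\em Penston profile}
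\begin{equation}\label{E:PENSTON}
y=\xi(1+\xi^2)^{\frac23},\qquad \tr=\frac1{6\pi(1+\xi^2)(1+\frac73\xi^2)},\qquad \tu=-\frac{2\xi}{3(1+\xi^2)^{\frac13}},\qquad \xi\ge0.
\end{equation}
These solutions matter in astrophysics because of the {\em similarity hypothesis}: a cloud which is initially far from self-similar should converge to one universal profile as it collapses. Simulations support this~\cite{Larson1969,FoCh,OgToNa,BrWi}.

On the rigorous side, Guo, Had\v zi\'c, and Jang~\cite{GHJ} proved that the LP solution exists. With Schrecker they constructed the profiles for $1<\gamma<\frac43$~\cite{GHJS1} and, with computer assistance, proved that the isothermal one is stable under small radial perturbations~\cite{GHJS2}. Other collapsing solutions are constructed in~\cite{GHJdust,Sandine,ChLi}. For implosion without gravity and its stability see~\cite{MRRS,ChShVi,CiRoSa}. Apart from~\cite{GHJS2}, the work closest to ours is~\cite{GHJdust}, where solutions with $1<\gamma<\frac43$ are built around a dust collapse. There the collapse surface is prescribed and the density is very flat at the centre. As far as we know, convergence to a collapse profile in the presence of pressure has only been proved for data which are either specially constructed or already close to that profile. We consider instead the following class.

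\begin{definition}[Admissible cloud]\label{D:ADM}
Let $(\varrho_0,u_0)$ be smooth radial data on a closed ball $\{r\le R\}\subset\R^3$, with $\varrho_0>0$. Let $r^0(t,r_0)$ be the dust flow, that is $\pa_t^2r^0=-m(0,r_0)/(r^0)^2$ with $(r^0,\pa_tr^0)=(r_0,u_0(r_0))$ at $t=0$. The data form an {\em admissible cloud} if
\begin{enumerate}
\item[(i)] every shell reaches the origin at a finite time $T^0(r_0)$, and $\pa_{r_0}r^0>0$ until then;
\item[(ii)] $T^0$ extends to a smooth even function with $(T^0)''(0)>0$ and $(T^0)'>0$ on $(0,R]$.
\end{enumerate}
\end{definition}

Every cloud at rest with $\varrho_0'\le0$ and $\varrho_0''(0)<0$ is admissible. Indeed, in that case $T^0=(3\pi/32\bar\varrho_0)^{1/2}$, where $\bar\varrho_0(r_0)$ is the mean density inside the shell, and $r^0=r_0\Upsilon(t/T^0)$ with a fixed decreasing function $\Upsilon$. Our main result describes the entire evolution of an admissible cloud when $k$ is small.

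\begin{theorem}[Universal collapse of cold clouds]\label{T:MAIN}
There exists $\gamma_\ast\in(\frac56,1)$ such that for each $\gamma\in(0,\gamma_\ast)$ there are a profile $(\tr,\tu)$ and constants $\rho_\infty,m_\infty>0$, depending only on $\gamma$, with the following property. Take any admissible cloud and any $M_1>0$ smaller than its mass. Then there are $k_0>0$ and a $C^\infty$-neighbourhood of the cloud such that, for all $0<k\le k_0$ and all radial data in this neighbourhood, the following hold.
\begin{enumerate}
\item[(a)] The shells with $m\le M_1$ move according to a smooth solution of~\eqref{E:CONT}--\eqref{E:EOS} until they reach the origin. Their arrival time is a continuous and strictly increasing function of $m$, with a limit $T>0$ as $m\to0$. Thus the solution is smooth for $t<T$, and for $t\ge T$ it is smooth in $r>0$ and feeds a continuously growing point mass $M(t)$.
\item[(b)] As $\tau\to0^+$, locally uniformly in $y\ge0$,
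\begin{align}
\tau^2\varrho\big(T-\tau,\ell(\tau)y\big)&\to\tr(y),& \frac{\tau}{\ell(\tau)}\,u\big(T-\tau,\ell(\tau)y\big)&\to\tu(y),\label{E:CONV}\\
\tau^2\varrho\big(T,\ell(\tau)\big)&\to\rho_\infty,& \frac{\tau^2}{\ell(\tau)^3}\,M(T+\tau)&\to m_\infty.\label{E:CONV2}
\end{align}
The length scale is
\begin{equation}\label{E:ELL}
\ell(\tau)=\begin{cases}
\ell_0\,\tau^{\frac76},& 0<\gamma<\frac56,\\[2pt]
\big(\frac{92}9(6\pi)^{\frac16}\,k\,|\log\tau|\big)^{\frac12}\,\tau^{\frac76},&\gamma=\frac56,\\[2pt]
\sqrt k\,\tau^{2-\gamma},&\frac56<\gamma<\gamma_\ast,
\end{cases}
\end{equation}
where only the constant $\ell_0>0$ depends on the solution.
\item[(c)] If $\gamma\le\frac56$, then $(\tr,\tu)$ is the Penston profile~\eqref{E:PENSTON}, $\rho_\infty=\frac1{14\pi}$ and $m_\infty=\frac29$. If $\gamma>\frac56$, then $(\tr,\tu)$ is a profile of LP type, and
\[
6\pi\tr(0)=1+\tfrac{225}{46}\big(\gamma-\tfrac56\big)+O\big((\gamma-\tfrac56)^2\big).
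\]
\end{enumerate}
\end{theorem}

\begin{remark}
In the three cases of~\eqref{E:ELL}, the density $\varrho(T,r)$ is asymptotic to a multiple of $r^{-12/7}$, $r^{-12/7}|\log r|^{6/7}$, and $r^{-2/(2-\gamma)}$ respectively. The point mass grows like $\tau^{3/2}$, $(\tau|\log\tau|)^{3/2}$, and $\tau^{4-3\gamma}$. For $\gamma\ge\frac56$ even the multiplicative constants are independent of the data.
\end{remark}

\begin{remark}
By scaling, taking $k$ small is the same as fixing $k$ and dilating the cloud until it contains many Jeans masses. The outermost layer $m>M_1$ is left out so that no boundary condition has to be chosen. Smooth flows are uniquely determined in the region $m\le M_1$ by the initial data alone, also after time $T$.
\end{remark}

We do not estimate $\gamma_\ast$, and Theorem~\ref{T:MAIN} does {\em not} cover the isothermal gas. For $\gamma=1$, and up to $\gamma=\frac43$, we can still show that the core loses the memory of the data.

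\begin{theorem}[A universal core for $\frac56<\gamma<\frac43$]\label{T:ANCIENT}
Let $\frac56<\gamma<\frac43$. There is a classical solution $(\varrho_\dagger,u_\dagger)$ of~\eqref{E:CONT}--\eqref{E:EOS} with $k=1$ on $(-\infty,0)\times\R^3$ with the following property. For every admissible cloud there are times $t_k$ and scales $\tau_k\asymp k^{\frac3{6\gamma-5}}$ such that, as $k\to0$,
\[
\Big(\tau_k^2\varrho,\ k^{-\frac12}\tau_k^{\gamma-1}u\Big)\big(t_k+\tau_kt,\ \sqrt k\,\tau_k^{2-\gamma}r\big)\longrightarrow(\varrho_\dagger,u_\dagger)(t,r)
\]
locally uniformly in $t<0$, $r\ge0$.
\end{theorem}

The solution $(\varrho_\dagger,u_\dagger)$ emerges from Penston's dust solution at $t=-\infty$ and describes the onset of pressure, see Proposition~\ref{P:ANCIENT}. Whether this single solution goes on to converge to the LP solution when $\gamma=1$ remains open.

\medskip

To prove the theorems we change variables three times. The computations are given in Lemma~\ref{L:REDUCTION}. First we label the shells by $\chi$ and introduce the unknown $\phi(t,\chi)$ through
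\begin{equation}\label{E:LABEL}
m=\tfrac29\chi^3,\qquad r=\chi\,\phi^{\frac23}.
\end{equation}
The mean density inside a shell is then $(6\pi\phi^2)^{-1}$. We regard $\phi$ as a radial function of $x\in\R^5$, $|x|=\chi$, and we write $\Lambda=x\cdot\nabla$. With $\ve:=\gamma(6\pi)^{1-\gamma}k$ the system becomes the wave equation
\begin{equation}\label{E:WAVE}
\phi_{tt}+\frac{1-\phi_t^2}{3\phi}=A\Big(\Delta\phi+\frac{|\nabla\phi|^2}{\phi}\Big),\qquad A:=\ve\,\phi^{\frac53-\gamma}\Big(\phi+\frac23\Lambda\phi\Big)^{-1-\gamma}.
\end{equation}
Next, where $\phi_t<0$ we take $s:=-\log\phi$ as the time variable. The unknowns are now $t(s,x)$ and $N:=-1/\phi_t$, and they satisfy
\begin{align}
\pa_st&=e^{-s}N,\label{E:H1}\\
\pa_sN+\frac{N(N^2-1)}3&=\frac{A}{1-A|\nabla t|^2}\Big(e^{-s}N^2\Delta t-2e^{-s}N\nabla t\cdot\nabla N+\frac{N(4-N^2)}3|\nabla t|^2\Big),\label{E:H2}
\end{align}
with $A=\ve e^{-(\frac53-\gamma)s}\big(e^{-s}+\frac{2\Lambda t}{3N}\big)^{-1-\gamma}$. Finally we magnify the centre. Let
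\begin{equation}\label{E:LAMBDAMU}
\l(s)^2:=\frac{e^{-s}}{\pa_\chi^2t(s,0)},\qquad \mu(s):=\frac{\ve\,e^{-(\frac83-2\gamma)s}}{\l(s)^2},\qquad z:=\frac x{\l(s)},\qquad\zeta:=|z|,
\end{equation}
and write
\[
t(s,x)=t(s,0)+e^{-s}\Theta(s,z),\qquad \Theta=\tfrac12\zeta^2+\psi(s,z),\qquad N=1+v(s,z).
\]
By the choice of $\l$ we have $\psi=O(\zeta^4)$. We set
\begin{gather*}
\nu:=2\gamma-\tfrac53,\qquad q:=\pa_\zeta^2v(s,0),\qquad b:=-\frac{\l'}{\l}=\frac{1+q}2,\\
D:=\pa_s+b\Lambda,\qquad \Pi v:=v-v(s,0)-\tfrac12q\zeta^2.
\end{gather*}
The equations then form the autonomous system
\begin{align}
Dv+\tfrac23v&=-v^2-\tfrac13v^3+\mu\,(\kappa\Delta\psi+\beta\cdot\nabla v+h),\label{E:V}\\
D\psi-\psi&=\Pi v,\label{E:PSI}\\
\mu'&=(\nu+q)\,\mu.\label{E:MU}
\end{align}
Its coefficients are the following functions of $(z,\mu,v,\nabla\psi)$:
\begin{equation}\label{E:COEFF}
\begin{gathered}
P=1+\frac{2\Lambda\Theta}{3N},\qquad H=P^{-1-\gamma},\qquad \Gamma=\frac H{1-\mu H|\nabla\Theta|^2},\\
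\kappa=\Gamma N^2,\qquad \beta=-2\Gamma N\nabla\Theta,\qquad h=\Gamma\Big(5N^2+\frac{N(4-N^2)}3|\nabla\Theta|^2\Big).
\end{gathered}
\end{equation}
The physical unknowns are recovered from
\begin{equation}\label{E:PHYS}
r=\sqrt{\frac\ve\mu}\;e^{-(2-\gamma)s}\zeta,\qquad \varrho=\frac{e^{2s}}{6\pi P},\qquad u=-\frac{2e^sr}{3N}.
\end{equation}
Penston's solution is the equilibrium $(v,\psi,\mu)=(0,0,0)$.

\subsection{Methodology}

A cold cloud follows the dust flow until its centre is very dense, and by then its core is close to Penston's solution. The difficulty is that the pressure, however small, is the top order term and acts for an infinite time $s$. Its strength relative to gravity in the core is $\mu$. Along Penston's solution $\mu$ would behave like $e^{\nu s}$, and this elementary count singles out $\gamma=\frac56$. The proof has three steps.

\begin{itemize}
\item {\em Step 1: The dust phase.} After one differentiation the equations are symmetric hyperbolic, uniformly down to $\ve=0$. This carries the large data into a small neighbourhood of $(v,\psi,\mu)=0$.

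\item {\em Step 2: Saturation of the pressure.} In the inner region $\zeta\le2$ the pair $(v,\psi)$ is damped and is driven by $\mu$. The pressure delays the centre more than the surrounding shells, which flattens the core and so weakens the pressure force. To leading order
\begin{equation}\label{E:LOGISTIC}
\mu'\approx\mu\,(\nu-a_\gamma\mu),\qquad a_\gamma:=\tfrac{14+20\gamma}5>0.
\end{equation}
Hence $\mu$ decays exponentially if $\nu<0$, decays like $1/s$ if $\nu=0$, and tends to a positive limit if $\nu>0$ is small. In the last case we show that any two solutions approach each other. The LP-type profile is obtained as their common limit, with no shooting and no spectral computation.

\item {\em Step 3: Accretion.} Each shell eventually leaves the inner region. From then on sound crosses only a small range of labels, and the shell falls almost freely into the origin.
\end{itemize}

Several ingredients are borrowed. The foliation by level sets of $\phi$ is a nonlinear version of the foliation by level sets of the dust flow in~\cite{GHJdust}. Since we use the unknown itself, the collapse surface need not be prescribed, and the unstable mode caused by time translation is absent. The damping of high derivatives in self-similar variables is used as in~\cite{MRRS,GHJS2}. The way a neutral mode produces a logarithm is familiar from the semilinear heat equation~\cite{FiKo,BrKu,MeZa}.

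\medskip
\noindent{\bf Plan of the paper.} Section~\ref{S:LOCAL} contains the derivation of the equations and the local theory. The outer region is treated in Section~\ref{S:OUTER}. Section~\ref{S:INNER} is the main part of the paper. There we prove the trichotomy (Proposition~\ref{P:CORE}), identify the LP-type profile (Proposition~\ref{P:PROFILE}), and construct the ancient solution (Proposition~\ref{P:ANCIENT}). The two theorems are proved in Section~\ref{S:MAIN}.

\section{Local well-posedness near the dust flow}\label{S:LOCAL}

\subsection{Derivation of the equations}

\begin{lemma}\label{L:REDUCTION}
Where $\phi>0$ and $\phi+\frac23\Lambda\phi>0$, the system~\eqref{E:CONT}--\eqref{E:EOS} is equivalent to~\eqref{E:WAVE}. Where in addition $\phi_t<0$ and $A|\nabla t|^2<1$, it is equivalent to~\eqref{E:H1}--\eqref{E:H2}. If moreover $\pa_\chi^2t(s,0)>0$, it is equivalent to~\eqref{E:V}--\eqref{E:MU}.
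\end{lemma}

\begin{proof}
Conservation of mass reads
\[
\varrho=\frac{\pa_\chi m}{4\pi r^2\pa_\chi r}=\frac1{6\pi J},\qquad J:=\phi^2+\tfrac13\Lambda(\phi^2).
\]
Thus $p'(\varrho)=\ve J^{1-\gamma}$, and the momentum equation is $r_{tt}+m/r^2=\ve J^{-\gamma}\pa_\chi J/\pa_\chi r$. Since $\Delta=\pa_\chi^2+\frac4\chi\pa_\chi$ on radial functions, \eqref{E:LABEL} gives
\[
r_{tt}+\frac m{r^2}=\frac23\chi\phi^{-\frac13}\Big(\phi_{tt}+\frac{1-\phi_t^2}{3\phi}\Big),\qquad \pa_\chi r=J\phi^{-\frac43},\qquad \pa_\chi J=\frac\chi3\Delta(\phi^2),
\]
and~\eqref{E:WAVE} follows.

Equation~\eqref{E:H1} is the definition of $N$. In the variables $(s,x)$ the old derivatives $\pa_t$ and $\nabla$ become $\frac1{\phi N}\pa_s$ and $\nabla-\frac{\nabla t}{\phi N}\pa_s$. Therefore the derivatives in~\eqref{E:WAVE} are
\[
\nabla\phi=\frac{\nabla t}N,\qquad \phi_{tt}=\frac{\pa_sN}{\phi N^3},\qquad \Delta\phi=\frac{\Delta t}N-\frac{2\nabla t\cdot\nabla N}{N^2}+\frac{|\nabla t|^2\pa_sN}{\phi N^3}.
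\]
Multiplying~\eqref{E:WAVE} by $\phi N^3$ we obtain
\begin{equation}\label{E:H2PRIME}
(1-A|\nabla t|^2)\,\pa_sN+\frac{N(N^2-1)}3=A\big(\phi N^2\Delta t-2\phi N\nabla t\cdot\nabla N+N|\nabla t|^2\big),
\end{equation}
which is~\eqref{E:H2}.

In the variables $(s,z)$ the derivative $\pa_s$ becomes $D$, and $A\phi^2\l^{-2}=\mu H$. This gives~\eqref{E:V}, while~\eqref{E:H1} becomes $D\Theta-\Theta=v-v(s,0)$. Two derivatives of the last equation at $\zeta=0$ yield $2b-1=q$. Equations~\eqref{E:PSI} and~\eqref{E:MU} follow.
\end{proof}

We record two consequences. First, the system~\eqref{E:H1}--\eqref{E:H2} is invariant under
\begin{equation}\label{E:SCALING}
(s,\,x,\,t,\,\ve)\mapsto\Big(s-s_1,\ \frac x{\l(s_1)},\ e^{s_1}\big(t-t(s_1,0)\big),\ \mu(s_1)\Big)
\end{equation}
for any fixed $s_1$. The rescaled solution has the data $(\Theta(s_1),1+v(s_1))$ at time zero. Second, if $\ve=0$ then $E(x):=(\phi_t^2-1)\phi^{-2/3}$ is conserved. Collapsing dust is therefore given by
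\begin{equation}\label{E:DUST}
N^0=\big(1+E(x)e^{-\frac23s}\big)^{-\frac12},\qquad t^0=T^0(x)-\int_s^\infty e^{-s'}N^0(s',x)\,ds'.
\end{equation}

\subsection{Existence, uniqueness, and the cold limit}

Both~\eqref{E:WAVE} and~\eqref{E:H1}--\eqref{E:H2} have the form
\begin{equation}\label{E:CLASS}
\pa_\theta f=a(\theta)\,g,\qquad \pa_\theta g=\mathcal F(f,g)+\ve\,(\hat\kappa\Delta f+\hat\beta\cdot\nabla g+\hat h).
\end{equation}
Here $a>0$, $\hat\kappa>0$, and $\hat\kappa,\hat\beta,\hat h$ are smooth functions of $(\theta,x,\ve,f,g,\nabla f)$ on an open set. For fixed $\ve>0$ this is a quasilinear symmetric hyperbolic system for $(f,g,\nabla f)$.

By a {\em lens} we mean a region $\{\theta_0\le\theta<\theta_1,\ \chi_-(\theta)\le|x|\le\chi_+(\theta)\}$, with $\chi_-\equiv0$ allowed, such that both radial characteristics exit transversally through the lateral boundary. We use the following classical facts~\cite{Kato,Majda}. Smooth radial data on the bottom of a lens determine a unique smooth radial solution for a short time. It can be continued as long as $(f,g,\nabla f)$ is bounded in $C^1$, takes values in a compact part of the above open set, and the transversality is uniform. On compact time intervals it depends continuously on $\ve>0$ and on the data in $H^6\times H^5$. In particular, solutions on two lenses agree on the intersection if they agree on its bottom. We use this without further comment to glue solutions.

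The next lemma supplies uniformity as $\ve\to0$. Given a solution $(f^0,g^0)$ of~\eqref{E:CLASS} with $\ve=0$, we put
\[
d_j(\theta;\Omega):=\|f-f^0\|_{H^j(\Omega)}+\|g-g^0\|_{H^j(\Omega)}+\sqrt\ve\,\big(1+\|f\|_{H^{j+1}(\Omega)}\big).
\]

\begin{lemma}[Cold limit]\label{L:COLD}
Let $\Omega'\Subset\Omega\subset\R^5$ be balls or annuli centred at the origin, and let $j\ge5$. Let $(f^0,g^0)$ be a smooth radial solution of~\eqref{E:CLASS} with $\ve=0$ on $[\theta_0,\theta_1]\times\overline\Omega$, with values in the domain of the coefficients. There are $\eta,C>0$ such that, for $\ve>0$ and smooth radial data with $d_j(\theta_0;\Omega)\le\eta$, the solution exists on a lens containing $[\theta_0,\theta_1]\times\Omega'$ and satisfies $d_j(\theta;\Omega')\le C\,d_j(\theta_0;\Omega)$.
\end{lemma}

\begin{proof}
Let $\sigma=\sqrt\ve$, $g_i=\pa_ig$, $W=\sigma\nabla^2f$, and $U=(f,g,\nabla f,\nabla g,W)$. The time derivatives of $f$, $g$, $\nabla f$ are smooth functions of $(\theta,x,\sigma,U)$. Differentiating~\eqref{E:CLASS} we find
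\[
\pa_\theta g_i=\sigma\hat\kappa\,\pa_lW_{il}+\sigma^2\hat\beta\cdot\nabla g_i+\dots,\qquad \pa_\theta W_{il}=\sigma a\,\pa_lg_i.
\]
Each omitted term which contains $\nabla^2f$ is at most quadratic in it and carries the factor $\sigma^2$. So the omitted terms are smooth in $(\theta,x,\sigma,U)$, including at $\sigma=0$. After multiplying the equation for $g_i$ by $a/\hat\kappa$ we obtain a system
\[
\mathcal A\,\pa_\theta U=\sigma\mathcal B^l\pa_lU+\mathcal C.
\]
Here $\mathcal A$ is diagonal and positive, the $\mathcal B^l$ are symmetric, and $\mathcal A,\mathcal B^l,\mathcal C$ are smooth in $(\theta,x,\sigma,U)$. For $\sigma=0$ this system is solved by $U^0=(f^0,g^0,\nabla f^0,\nabla g^0,0)$. Hence $Z=U-U^0$ solves $\mathcal A\pa_\theta Z=\sigma\mathcal B^l\pa_lZ+\tilde{\mathcal C}$, where $\tilde{\mathcal C}$ is smooth and vanishes at $(\sigma,Z)=0$.

Let $\Omega(\theta)$ shrink from $\Omega$ at a fixed positive speed, so slowly that it always contains $\overline{\Omega'}$. For small $\sigma$ this defines a lens, and the boundary terms in the energy identity have the good sign. Since $j-1>\frac52+1$, the standard energy estimate gives
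\[
\|Z(\theta)\|_{H^{j-1}(\Omega(\theta))}\le C\big(\|Z(\theta_0)\|_{H^{j-1}(\Omega)}+\sigma\big)
\]
as long as the left-hand side is small, with $C$ independent of $\sigma$. A continuity argument completes the proof.
\end{proof}

\section{The outer region}\label{S:OUTER}

Away from the label $\chi=0$, the conclusion of Lemma~\ref{L:COLD} persists up to $s=\infty$, that is, until the shells reach the origin.

\begin{proposition}[Free fall of the outer shells]\label{P:OUTER}
Let $0<\gamma\le1$, and let $\Omega'\Subset\Omega$ be annuli with $0\notin\overline\Omega$. Let $(t^0,N^0)$ be a smooth dust solution~\eqref{E:DUST} on $[s_0,\infty)\times\overline\Omega$ with $\pa_\chi t^0\ge c_0>0$. For every $\eta>0$ there is $\eta'>0$, independent of $\gamma$, with the following property. If $\ve>0$ and smooth radial data satisfy $d_5(s_0;\Omega)\le\eta'$, then the solution of~\eqref{E:H1}--\eqref{E:H2} exists on a lens containing $[s_0,\infty)\times\Omega'$, and
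\[
|t-t^0|+|\pa_\chi t-\pa_\chi t^0|+|N-N^0|\le\eta\qquad\text{on }[s_0,\infty)\times\Omega'.
\]
The arrival time $\T:=\lim_{s\to\infty}t(s,\cdot)$ exists in $C^1(\Omega')$. Its values depend continuously on $\ve>0$ and on the data in $H^6\times H^5$.
\end{proposition}

\begin{proof}
Choose an annulus $\{\chi_-<\chi<\chi_+\}$ strictly between $\Omega'$ and $\Omega$, and let $s_1$ be large. If $\eta'$ is small depending on $s_1$, then Lemma~\ref{L:COLD} gives the solution on this annulus up to $s_1$. For $s\ge s_1$ we work on the interval
\[
I(s)=\big[\chi_-+e^{-s_1}-e^{-s},\ \chi_+-e^{-s_1}+e^{-s}\big].
\]
Put $v=N-1$ and $\hat\ve=\ve e^{-(\frac53-\gamma)s}$, so that $\hat\ve'\le-\frac23\hat\ve$. The equations read
\[
\pa_st=e^{-s}(1+v),\qquad \pa_sv+\tfrac23v=-v^2-\tfrac13v^3+\hat\ve\,\big(e^{-s}\hat\kappa\,\pa_\chi^2t+e^{-s}\hat\beta\,\pa_\chi v+\hat h\big).
\]
Here $\hat\kappa>0$, $\hat\beta$, $\hat h$ are new coefficients. As long as $\pa_\chi t\ge c_0/2$ and $v,\hat\ve$ are small, they are smooth in $(\chi,e^{-s},\hat\ve,v,\pa_\chi t)$ {\em up to $e^{-s}=0$}. Let
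\[
\E:=\|v\|_{H^5(I(s))}^2+\hat\ve\int_{I(s)}\hat\kappa\,(\pa_\chi^6t)^2\,d\chi,
\]
and assume as a bootstrap that $\|t-t^0\|_{H^5(I(s))}+\E^{1/2}\le\bar\eta$, with $\bar\eta$ small.

We differentiate $\E$. The two terms containing $\pa_\chi^7t$ and $\hat\kappa\,\pa^6_\chi v$ add up to $2\hat\ve e^{-s}\int\hat\kappa\,\pa_\chi(\pa_\chi^5v\,\pa_\chi^6t)$. We integrate this expression by parts, and likewise the top order term with $\hat\beta$. The resulting boundary terms are at most $C\sqrt{\hat\ve}\,e^{-s}$ times the energy density. They are absorbed by the motion of the endpoints, which have speed $e^{-s}$.

By the Moser inequalities, the commutators and the remaining pressure terms are bounded in $L^2$ by $C\hat\ve(1+\|t\|_{H^6})\le C(\hat\ve+\sqrt{\hat\ve\E})$. The equations also give $|\pa_s\hat\kappa|\le C(e^{-s}+\hat\ve+\bar\eta)$. Altogether
\[
\E'\le-\tfrac23\E+C\big(\bar\eta+e^{-s_1}+\sqrt\ve\big)\E+C\ve\,\E^{\frac12}\le-\tfrac12\E+C\ve^2.
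\]
Hence $\E^{1/2}\le Ce^{-\frac23s_1}+C(s_1)\eta'$. By integrating $\pa_s(t-t^0)=e^{-s}(N-N^0)$, the same bound holds for $\|t-t^0\|_{H^5}$. We choose first $s_1$ large and then $\eta'$ small. This closes the bootstrap and proves the stated estimate.

Finally $\|\T-t(s)\|_{C^1(\Omega')}\le Ce^{-s}$, uniformly in the data. So the continuity of $\T$ follows from continuous dependence on finite time intervals.
\end{proof}

\section{The inner region $0\le\zeta\le2$}\label{S:INNER}

We now study~\eqref{E:V}--\eqref{E:MU} on the ball $B=\{|z|\le2\}\subset\R^5$. All functions are radial. We write $\|\cdot\|$ and $\|\cdot\|_j$ for the norms of $L^2(B)$ and $H^j(B)$, and we recall that $H^j(B)\subset C^{j-3}(B)$. For pairs $(v,\psi)$ with $\psi=O(\zeta^4)$ we set
\[
\|(v,\psi)\|_{j,\mu}^2:=\|v\|_j^2+\|\psi\|_j^2+\mu\|\psi\|_{j+1}^2,\qquad \psi_4:=\pa_\zeta^4\psi(0).
\]
The constants $c,C$ in this section do not depend on $\gamma\in(0,\frac43)$.

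\subsection{The linear estimate}

Given functions $\mu(s)>0$, $b(s)$, $\kappa(s,z)$, $\beta(s,z)$, we consider the linear system
\begin{equation}\label{E:LIN}
Dv+\tfrac23v=\mu\,(\kappa\Delta\psi+\beta\cdot\nabla v)+F,\qquad D\psi-\psi=\Pi v+G,
\end{equation}
where $\psi$ and $G$ are $O(\zeta^4)$. For $j\in\{7,8\}$ and a small constant $\delta_0$ we define
\begin{equation}\label{E:ENERGY}
\E_j:=v(0)^2+\sum_{i=2}^j\|\nabla^iv\|^2+\delta_0\Big(\psi_4^2+\sum_{i=5}^j\|\nabla^i\psi\|^2\Big)+\mu\int_B\kappa\,|\nabla^{j+1}\psi|^2.
\end{equation}
A radial $v$ with $\nabla^2v=0$ is constant. A radial $\psi=O(\zeta^4)$ with $\nabla^5\psi=0$ is a multiple of $\zeta^4$. By Rellich's theorem, the terms of~\eqref{E:ENERGY} containing $v$ are therefore equivalent to $\|v\|_j^2$, and the bracket is equivalent to $\|\psi\|_j^2$. Thus $\E_j\simeq\|(v,\psi)\|_{j,\mu}^2$ when $\kappa\simeq1$ and $\mu\le1$.

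\begin{lemma}\label{L:LINEAR}
There are $\delta_0,\eta,c,C>0$ such that the following holds. Assume that
\begin{equation}\label{E:HYP}
|b-\tfrac12|\le\eta,\quad \mu'\le2\mu,\quad \tfrac1{30}\le\kappa\le2,\quad D\kappa\le\tfrac12\kappa,\quad \sqrt\mu\,\big(1+\|\kappa\|_8+\|\beta\|_8\big)\le\eta.
\end{equation}
Then solutions of~\eqref{E:LIN} which are locally bounded in $H^{j+1}\times H^{j+2}$ satisfy
\[
\E_j'\le-4c\,\E_j+C\,\|(F,G)\|_{j,\mu}\,\E_j^{\frac12},\qquad j=7,8.
\]
\end{lemma}

\begin{proof}
We use $\nabla^iD=(D+ib)\nabla^i$ and the identity
\[
\frac d{ds}\int_Bf=\int_B(Df+5bf)-2b\int_{\pa B}f.
\]
The left-hand sides of~\eqref{E:LIN}, together with the derivatives of the weight $\mu\kappa$, contribute to the derivative of each summand of $\E_j$ at most the following multiple of that summand:
\[
\begin{array}{c|c|c|c|c}
v(0)^2&\|\nabla^iv\|^2,\ i\ge2&\psi_4^2&\|\nabla^i\psi\|^2,\ i\ge5&\mu\int\kappa|\nabla^{j+1}\psi|^2\\[2pt]\hline
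\rule{0pt}{13pt}-\frac43&-\frac43-(2i-5)b&2-8b&2-(2i-5)b&\frac92-(2j-3)b
\end{array}
\]
For small $\eta$ all these numbers are at most $-\frac25$. The boundary terms produced in this way are nonpositive, and they include
\begin{equation}\label{E:FLUX}
-2b\int_{\pa B}\big(|\nabla^jv|^2+\mu\kappa|\nabla^{j+1}\psi|^2\big).
\end{equation}

The term $\Pi v$ contributes at most $C\delta_0\|v\|_j\|\psi\|_j\le C\sqrt{\delta_0}\,\E_j$ through the bracket in~\eqref{E:ENERGY}, with $C$ independent of $\delta_0$. We fix $\delta_0$ so that this is at most $\frac1{10}\E_j$.

By the product and commutator estimates and~\eqref{E:HYP},
\[
\mu\|\kappa\Delta\psi+\beta\cdot\nabla v\|_{j-1}+\mu\big\|[\nabla^j,\kappa]\Delta\psi\big\|+\mu\big\|[\nabla^j,\beta]\cdot\nabla v\big\|\le C\eta\,\|(v,\psi)\|_{j,\mu}.
\]
So all pressure terms below the top order contribute at most $C\eta\,\E_j$. Since $\nabla^{j+1}\Pi v=\nabla^{j+1}v$, the top order terms are
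\[
2\mu\int_B\kappa\,\big(\nabla^jv\cdot\Delta\nabla^j\psi+\nabla^{j+1}v\cdot\nabla^{j+1}\psi\big)+\mu\int_B\beta\cdot\nabla|\nabla^jv|^2.
\]
The bracket in the first integral is a divergence. After integration by parts, the interior terms contain $\nabla\kappa$ or $\operatorname{div}\beta$ and are at most $C\eta\,\E_j$. The boundary terms are at most $C\eta$ times the integral in~\eqref{E:FLUX}, and so they are absorbed. We estimate the sources by the Cauchy-Schwarz inequality and take $\eta$ small.
\end{proof}

\subsection{A priori bounds}

We call a solution of~\eqref{E:V}--\eqref{E:MU} with $\mu>0$ {\em small} on a time interval if on that interval
\begin{equation}\label{E:SMALL}
\|(v,\psi)\|_{8,\mu}+\sqrt\mu\le\eta_0.
\end{equation}
The absolute constant $\eta_0$ will be decreased finitely many times, the last time in Section~\ref{S:MAIN}. For a small solution we set $X:=\E_8^{1/2}$, with $\kappa$ from~\eqref{E:COEFF}. The characteristic speeds at $\zeta=2$ are $2b+O(\sqrt\mu)>0$, so $\{|x|\le2\l(s)\}$ is a lens. Hence a smooth solution can be continued as long as it stays small. Differential inequalities for norms are understood in the sense of Dini derivatives.

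\begin{lemma}[Damping and the equation for $\mu$]\label{L:APRIORI}
A small smooth solution satisfies
\begin{equation}\label{E:XINEQ}
X'\le-cX+C\mu.
\end{equation}
Moreover, with $a_\gamma$ as in~\eqref{E:LOGISTIC}, the function $L:=\log\mu+\frac35q$ satisfies
\begin{equation}\label{E:LEQN}
L'=\nu-a_\gamma\mu+\mathcal R\big(\mu,v(0),q,\psi_4\big).
\end{equation}
Here $\mathcal R$ is a smooth function which vanishes at the origin together with its gradient.
\end{lemma}

\begin{proof}
We check~\eqref{E:HYP}. The first two conditions hold because $|q|\le C\eta_0$ and $\nu<1$. At $(\mu,v,\psi)=0$ we have $\kappa=(1+\frac23\zeta^2)^{-1-\gamma}$, which is decreasing in $\zeta$ and lies in $[\frac1{21},1]$. By the equations, $\mu'$, $Dv$ and $D\nabla\psi$ are $O(\eta_0)$ pointwise. This gives the two conditions on $\kappa$. Finally, the Moser inequality yields
\[
\sqrt\mu\,\big(\|\kappa\|_8+\|\beta\|_8+\|h\|_8\big)\le C\sqrt\mu\,(1+\|\psi\|_9)\le C(\sqrt\mu+X).
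\]
We may therefore apply Lemma~\ref{L:LINEAR} with $G=0$ and $F=-v^2-\frac13v^3+\mu h$. Since $\|F\|_8\le C(X^2+\sqrt\mu X+\mu)$, we obtain~\eqref{E:XINEQ}.

Next we differentiate~\eqref{E:V} twice at $\zeta=0$. As $2b=1+q$, we get
\[
q'+\tfrac53q=-q^2-\big(2v(0)+v(0)^2\big)q+\mu Q,\qquad Q:=\pa_\zeta^2\big(\kappa\Delta\psi+\beta\cdot\nabla v+h\big)\big|_{\zeta=0}.
\]
The quantity $Q$ is a smooth function of $(\mu,v(0),q,\psi_4)$. Its value at the origin is
\[
\pa_\zeta^2\Big[\big(1+\tfrac23\zeta^2\big)^{-1-\gamma}(5+\zeta^2)\Big]_{\zeta=0}=2-\tfrac{20}3(1+\gamma)=-\tfrac53a_\gamma.
\]
Since $L'=\nu+q+\frac35q'$ by~\eqref{E:MU}, this proves~\eqref{E:LEQN}.
\end{proof}

For two solutions, indexed by $1$ and $2$, we write $\delta f=f_1-f_2$. We denote by $\hat X$ the quantity $\E_7^{1/2}$ for the pair $(\delta v,\delta\psi)$, formed with $\mu_1$ and $\kappa_1$.

\begin{lemma}[Difference of two solutions]\label{L:DIFF}
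Suppose that two small solutions satisfy $X_i\le\sqrt{\mu_i}$ for $i=1,2$, and $\frac1{100}\le\mu_1/\mu_2\le100$. Then
\[
\hat X'\le-c\hat X+C|\delta\mu|.
\]
\end{lemma}

\begin{proof}
The difference solves~\eqref{E:LIN} with the coefficients of the first solution and with
\begin{align*}
F&=-\delta b\,\Lambda v_2-\delta\big(v^2+\tfrac13v^3\big)+\delta(\mu\kappa)\Delta\psi_2+\delta(\mu\beta)\cdot\nabla v_2+\delta(\mu h),\\
G&=-\delta b\,\Lambda\psi_2.
\end{align*}
By assumption $\|v_i\|_8+\|\psi_i\|_8\le C\sqrt{\mu_1}$ and $\|\psi_i\|_9\le C$. Furthermore $|\delta b|\le C\hat X$, and
\[
\|\delta(\mu\kappa)\|_7+\|\delta(\mu\beta)\|_7+\|\delta(\mu h)\|_7\le C|\delta\mu|+C\mu_1\big(\|\delta v\|_7+\|\delta\psi\|_8\big)\le C|\delta\mu|+C\sqrt{\mu_1}\,\hat X.
\]
Hence $\|(F,G)\|_{7,\mu_1}\le C|\delta\mu|+C\sqrt{\mu_1}\,\hat X$. We conclude by Lemma~\ref{L:LINEAR} with $j=7$.
\end{proof}

\subsection{Global existence and the three regimes}

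\begin{proposition}[Asymptotics of the core]\label{P:CORE}
There exists $\gamma_\ast\in(\frac56,1)$ such that for each $\gamma\in(0,\gamma_\ast)$ there is $\eta_1>0$ with the following property. Smooth data at $s=s_0$ with $\mu>0$ and $\|(v,\psi)\|_{8,\mu}+\sqrt\mu\le\eta_1$ generate a solution which is small on $[s_0,\infty)$. As $s\to\infty$ it behaves as follows.
\begin{enumerate}
\item[(a)] If $\gamma<\frac56$, then $X\to0$ and $e^{-\nu s}\mu$ has a positive limit.
\item[(b)] If $\gamma=\frac56$, then $X\to0$ and $s\mu\to\frac{15}{92}$.
\item[(c)] If $\gamma>\frac56$, then $(v,\psi,\mu)$ converges exponentially in $H^7\times H^8\times\R$ to a steady state $(v_\ast,\psi_\ast,\mu_\ast)$ which does not depend on the data. It satisfies
\begin{equation}\label{E:STEADY}
\mu_\ast=\frac\nu{a_\gamma}+O(\nu^2),\qquad v_\ast(0)=\frac{15}2\mu_\ast+O(\nu^2),\qquad \|(v_\ast,\psi_\ast)\|_{8,\mu_\ast}\le C\nu.
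\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
We take $s_0=0$ and denote the initial values by $X_0,\mu_0$.

\smallskip\noindent{\em Proof of part (a).} As long as the solution is small and $|q|\le|\nu|/2$, equation~\eqref{E:MU} gives $\mu\le\mu_0e^{-|\nu|s/2}$. Then~\eqref{E:XINEQ} gives $X\le X_0+C\mu_0$. If $\eta_1$ is small depending on $\nu$, both conditions therefore persist for all time, and $X$ decays exponentially. So $q$ is integrable, and the claim on $\mu$ follows from~\eqref{E:MU}.

\smallskip\noindent{\em Trapping for $\nu\ge0$.} For a small solution we may assume $|q|\le c/2$. Then $\mu(s')\le e^{c(s-s')/2}\mu(s)$ for $s'\le s$, and~\eqref{E:XINEQ} yields
\begin{equation}\label{E:SLAVED}
X(s)\le X_0e^{-cs}+C\mu(s).
\end{equation}
Hence the remainder in~\eqref{E:LEQN} can be written as $\mathcal R=g(s)(\mu^2+X_0^2e^{-2cs})$ with $|g|\le C$. We set
\[
\bar\mu:=\exp\Big(L-X_0^2\int_0^sg(s')e^{-2cs'}\,ds'\Big).
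\]
For small $\eta_0$ we have $\frac12\le\bar\mu/\mu\le2$, and $a_\gamma-g\mu\in[5,8]$ when $\gamma\in[\frac56,1]$. Therefore
\begin{equation}\label{E:MUBAR}
\bar\mu'=\bar\mu\big(\nu-(a_\gamma-g\mu)\mu\big),\qquad \bar\mu\,(\nu-16\bar\mu)\le\bar\mu'\le\bar\mu\,(\nu-2\bar\mu).
\end{equation}
In particular $\bar\mu\le\max\{2\mu_0,\nu/2\}$. If $\eta_1$ and $\gamma_\ast-\frac56$ are small, this bound and~\eqref{E:SLAVED} improve~\eqref{E:SMALL}. So the solution is global and small.

\smallskip\noindent{\em Proof of part (b).} If $\nu=0$, then $\bar\mu\to0$ by~\eqref{E:MUBAR}, and $X\to0$ by~\eqref{E:SLAVED}. Thus $q\to0$, and $\bar\mu/\mu$ has a limit $c_\infty>0$. By~\eqref{E:MUBAR} we have $(1/\bar\mu)'\to a_\gamma/c_\infty$. It follows that $s\mu\to1/a_{5/6}=\frac{15}{92}$.

\smallskip\noindent{\em Proof of part (c).} By~\eqref{E:MUBAR} and~\eqref{E:SLAVED}, for all large $s$
\begin{equation}\label{E:WINDOW}
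\frac\nu{40}\le\mu\le2\nu,\qquad X\le C\nu\le\sqrt\mu.
\end{equation}
Consider two solutions which satisfy~\eqref{E:WINDOW}, and let $Y=\delta L$. By the mean value theorem $\delta\mu=\tilde\mu\,(Y-\frac35\delta q)$ for some $\tilde\mu\in[\frac\nu{40},2\nu]$. Moreover $|\delta q|\le C\hat X$ and $|\delta\mathcal R|\le C\nu(\hat X+|\delta\mu|)$. Since $a_\gamma\ge6$, equation~\eqref{E:LEQN} and Lemma~\ref{L:DIFF} give, for small $\nu$,
\[
|Y|'\le-\frac\nu8|Y|+C\nu\hat X,\qquad \hat X'\le-\frac c2\hat X+C\nu|Y|.
\]
Decreasing $\gamma_\ast$ if necessary, we deduce
\begin{equation}\label{E:CONTRACTION}
\big(|Y|+\sqrt\nu\,\hat X\big)'\le-\frac\nu{10}\big(|Y|+\sqrt\nu\,\hat X\big).
\end{equation}
We apply this to a solution and its time translates by $\sigma\in[0,1]$. It shows that the solution converges exponentially in $H^7\times H^8\times\R$. The limit is a steady state, and it inherits the bounds~\eqref{E:WINDOW}. Applied to two different solutions, \eqref{E:CONTRACTION} shows that their limits coincide. The first two formulas in~\eqref{E:STEADY} follow from~\eqref{E:LEQN} and from~\eqref{E:V} at $z=0$.
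\end{proof}

\subsection{Regularity and the sonic point of the limiting profile}

In this subsection $\frac56<\gamma<\gamma_\ast$, and $\Theta,N,P,H,\mu,b$ refer to the steady state of Proposition~\ref{P:CORE}(c). Equation~\eqref{E:MU} gives $q=-\nu$, and thus $b=\frac43-\gamma$. Equation~\eqref{E:PSI} becomes
\begin{equation}\label{E:W}
w:=N(0)-\Theta=N-b\Lambda\Theta.
\end{equation}
A radial function which is $O(\nu)$ in $C^2$ has derivative $O(\nu\zeta)$. So by~\eqref{E:STEADY}, after decreasing $\gamma_\ast$, we have $\Theta'\ge\zeta/2$ and $P'\ge\zeta$. In particular $w$ decreases and has exactly one zero $\zeta_T=\sqrt2+O(\nu)$. By~\eqref{E:PHYS}, the steady state describes a self-similar solution~\eqref{E:SS} with $\tau=e^{-s}w$. Its profile is
\begin{equation}\label{E:PROFILE}
y=K\zeta\,w^{-\alpha},\qquad \tr=\frac{w^2}{6\pi P},\qquad \tu=-\frac{2yw}{3N},\qquad 0\le\zeta<\zeta_T.
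\end{equation}
Here $\alpha=2-\gamma$, and $K=(\ve/k\mu_\ast)^{1/2}$ depends only on $\gamma$.

\begin{proposition}\label{P:PROFILE}
If $\gamma_\ast$ is sufficiently close to $\frac56$, then the steady state is smooth on $B$, and~\eqref{E:PROFILE} is a profile of LP type.
\end{proposition}

\begin{proof}
{\em Monotonicity.} The map $\zeta\mapsto y$ increases from $0$ to $\infty$. The density $\tr$ decreases, and
\begin{equation}\label{E:RHOINF}
y^{2/\alpha}\tr\to\rho_\infty:=\frac{(K\zeta_T)^{2/\alpha}}{6\pi P(\zeta_T)}\qquad\text{as }y\to\infty.
\end{equation}
By~\eqref{E:W} we have $\tom=2-\gamma-\frac{2w}{3N}=bP$. This increases from $\frac43-\gamma$ to $2-\gamma$.

\smallskip\noindent{\em The sonic point.} Using $\gamma(6\pi)^{1-\gamma}=K^2\mu$ we compute
\[
y^2\tom^2-\gamma\tr^{\gamma-1}=K^2w^{2\gamma-4}P^2S,\qquad S:=b^2\zeta^2-\mu Hw^2.
\]
Now $S(0)<0<S(\zeta_T)$ and $S'=(\frac12+O(\nu))\zeta$ on $[0,2]$. So $S$ has exactly one zero $\zeta_s$, and $\zeta_s^2=4\mu(1+O(\nu))$.

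\smallskip\noindent{\em Smoothness.} We know that $\Theta\in H^9(B)\subset C^6(B)$. We substitute $N=N(0)-\Theta+b\Lambda\Theta$ in the rescaled form of~\eqref{E:H2PRIME} and obtain a quasilinear equation of second order for $\Theta$. It is elliptic near $z=0$, so $\Theta$ is smooth there. For $\zeta>0$, with $\Theta_1:=\Theta'$, it reads $S\Theta''=\mathcal G$, where
\[
\mathcal G=(1-b)\Theta_1\big(b\zeta+\mu H\Theta_1(2N-b\zeta\Theta_1)\big)-\frac{N(N^2-1)}3+\mu H\Big(\frac{4N^2\Theta_1}\zeta+N\Theta_1^2\Big).
\]
Both $S$ and $\mathcal G$ are smooth functions of $(\zeta,\Theta,\Theta_1)$. Hence $\Theta$ is smooth for $\zeta\ne\zeta_s$. At $\zeta_s$ we use $\pa N/\pa\Theta_1=b\zeta$ to find
\[
\frac{\pa\mathcal G}{\pa\Theta_1}=\Big(\frac14-\frac13+1+O(\nu)\Big)\zeta_s,\qquad \frac{\pa S}{\pa\Theta_1}=O(\nu)\,\zeta_s.
\]
Suppose that $\Theta\in C^{j+1}$ for some $j\ge5$. We differentiate the equation $j$ times and divide by $S/(\zeta-\zeta_s)$. For $\zeta\ne\zeta_s$ the function $f=\Theta^{(j+1)}$ then solves $(\zeta-\zeta_s)f'+n(\zeta)f=g(\zeta)$. Here $n$ and $g$ are $C^1$ near $\zeta_s$, and
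\[
n_s:=n(\zeta_s)=j+\frac{\Theta''\,\pa S/\pa\Theta_1-\pa\mathcal G/\pa\Theta_1}{S'}\Big|_{\zeta_s}=j-\frac{11}6+O(\nu)>0.
\]
The integrating factor $\mathcal I=\exp\int_{\zeta_s}^\zeta\frac{n(\zeta')-n_s}{\zeta'-\zeta_s}\,d\zeta'$ is $C^1$. As $f$ is bounded,
\[
(\mathcal If)(\zeta)=\int_0^1\sigma^{n_s-1}(\mathcal Ig)\big(\zeta_s+\sigma(\zeta-\zeta_s)\big)\,d\sigma.
\]
Thus $f\in C^1$. By induction $\Theta$, and with it $N$, is smooth.
\end{proof}

\subsection{The ancient solution}

For larger $\gamma$ the value at which $\mu$ would saturate lies outside the range~\eqref{E:SMALL}. The next proposition shows that all solutions with very small initial $\mu$ move away from Penston's solution along the same trajectory.

\begin{proposition}\label{P:ANCIENT}
Let $\frac56<\gamma<\frac43$. There are $\eta_1,\mu_\dagger>0$ and a small solution $U_\dagger=(v,\psi,\mu)$ on $(-\infty,0]$ with
\begin{equation}\label{E:ANCIENT}
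\mu(0)=\mu_\dagger,\qquad \tfrac12\le\frac{\mu(s)}{\mu_\dagger e^{\nu s}}\le2,\qquad X\le C\mu,
\end{equation}
such that the following holds. Let $U_n$ be smooth solutions whose data at $s_0$ satisfy $\|(v_n,\psi_n)\|_{8,\mu_n}\le\eta_1$ and $0<\mu_n(s_0)\to0$. Then for large $n$ the solution $U_n$ stays small up to a time $s_n$ with $\mu_n(s_n)=\mu_\dagger$, and $e^{-\nu s_n}\asymp\mu_n(s_0)$. Moreover $U_n(s_n+\cdot)\to U_\dagger$ in $H^7\times H^8\times\R$, locally uniformly on $(-\infty,0]$.
\end{proposition}

\begin{proof}
Take $\eta_1$ and $\mu_\dagger$ small depending on $\nu$. As long as $\mu_n\le\mu_\dagger$, inequality~\eqref{E:XINEQ} keeps the solution small and gives $|q_n|\le\nu/2$. So $\mu_n$ grows at least at the exponential rate $\nu/2$, and it reaches $\mu_\dagger$ at some time $s_n$. Since $\mu_n$ is increasing, we have $X_n\le C\eta_1e^{-c(s-s_0)}+C\mu_n$. Hence
\[
\int_{s_0}^{s_n}|q_n|\,ds\le C\Big(\eta_1+\frac{\mu_\dagger}\nu\Big)\le\log2.
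\]
By~\eqref{E:MU}, $\mu_n(s)$ is within a factor $2$ of $\mu_\dagger e^{\nu(s-s_n)}$. In particular $s_n\to\infty$.

On compact subsets of $(-\infty,0]$ the translates $U_n(s_n+\cdot)$ are bounded in $H^8\times H^9\times\R$, and their time derivatives are bounded in $H^7\times H^8\times\R$. So every subsequence has a further subsequence which converges to a small solution satisfying~\eqref{E:ANCIENT}.

It remains to see that two such solutions coincide. They satisfy the assumptions of Lemma~\ref{L:DIFF}, and $\hat X$ is bounded. Since $\delta\log\mu(s)=-\int_s^0\delta q$, we have
\[
|\delta\mu(s)|\le C\mu_\dagger|s|e^{\nu s}\sup\hat X\le C\frac{\mu_\dagger}\nu\sup\hat X.
\]
Integrating the inequality of Lemma~\ref{L:DIFF} from $-\infty$ gives $\sup\hat X\le C\frac{\mu_\dagger}\nu\sup\hat X$. For small $\mu_\dagger$ this forces $\hat X=0$ and $\delta\mu=0$.
\end{proof}

\section{Proof of the main theorems}\label{S:MAIN}

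We first fix $\eta_0$. We apply Proposition~\ref{P:OUTER} with $\eta=\frac1{10}$ to Penston's solution
\begin{equation}\label{E:PENSTONH}
t^0=1-e^{-s}+\tfrac12\chi^2,\qquad N^0=1,\qquad s\ge0,
\end{equation}
on $\Omega=\{\frac14<\chi<2\}$ and $\Omega'=\{\frac12<\chi<\frac32\}$. We take $\eta_0$ so small that, whenever~\eqref{E:SMALL} holds, the data $(\Theta,1+v)$ with $\ve=\mu$ satisfy the hypothesis of that proposition, and $|v|\le\frac1{10}$. The constants $\gamma_\ast$ and $\eta_1$ are then given by Section~\ref{S:INNER}.

\begin{proof}[Proof of Theorem~\ref{T:MAIN}]
{\em Step 1: The dust phase.} Smooth radial data give smooth radial functions $\phi(0,\cdot)$ and $\phi_t(0,\cdot)$ of $x$, which depend continuously on the data. Indeed $\phi=(6\pi\bar\varrho_0)^{-1/2}$, $\chi=r_0\phi^{-2/3}$, and $\phi_t=\frac32\phi u_0/r_0$. Let $\chi_1$ be the label of the mass $M_1$. Choose $\chi_2>\chi_1$ smaller than the outermost label of the given cloud. Let $\phi^0$ be the dust flow of that cloud.

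For large $s$ the dust flow has the form~\eqref{E:DUST}. So $t^0-T^0=O(e^{-s})$ and $N^0-1=O(e^{-2s/3})$, together with all $x$-derivatives. By Definition~\ref{D:ADM}(ii), if $s_0$ is large then $\pa_\chi t^0\ge c\chi$ for $s\ge s_0$, and the scale~\eqref{E:LAMBDAMU} satisfies $\l(s_0)^2\asymp e^{-s_0}$. By Taylor's formula, the rescaled dust at $s_0$ has $v=O(e^{-2s_0/3})$ and $\psi=O(e^{-s_0})$ in $H^9(B)$. We fix $s_0$ so large that $\|v\|_8+\|\psi\|_9\le\eta_1/4$ and $3\l(s_0)<\chi_1$.

On the compact set $\{\chi\le\chi_2,\ 0\le t\le t^0(s_0+1,x)\}$ we have $\phi^0>0$. By Definition~\ref{D:ADM}(i) we also have $\phi^0+\frac23\Lambda\phi^0>0$ there. We cover this set by finitely many products $[0,\theta_1]\times\Omega'$ to which Lemma~\ref{L:COLD} applies. If $k$ is small and the data are close to the cloud, then the solution of~\eqref{E:WAVE} exists on this set and is as close to $\phi^0$ in $C^{10}$ as we wish.

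By the implicit function theorem, $(t,N)$ is then $C^9$-close to $(t^0,N^0)$ on $\{s=s_0\}$. Moreover $\mu(s_0)\asymp k$. So the hypothesis of Proposition~\ref{P:CORE} holds. This step works for all $\gamma<\frac43$.

\smallskip\noindent{\em Step 2: Proof of part (a).} Proposition~\ref{P:CORE} gives a small solution in the inner region $\{s\ge s_0,\ \chi\le2\l(s)\}$. Since $b\ge\frac14$, the scale $\l(s)$ decreases to zero.

For each $s_1\ge s_0$ we rescale by~\eqref{E:SCALING} and apply Proposition~\ref{P:OUTER} with the dust solution~\eqref{E:PENSTONH}. This extends the solution to
\[
\big\{s\ge s_1,\ \tfrac12\l(s_1)<\chi<\tfrac32\l(s_1)\big\}.
\]
Every label in $(0,\l(s_0)]$ equals $\l(s_1)$ for some $s_1$, so these labels are now covered for all $s$. For the labels in $[\l(s_0),\chi_1]$ we apply Proposition~\ref{P:OUTER} once more, with the dust flow of the cloud, after decreasing $k_0$ and the neighbourhood. The pieces agree on their overlaps by uniqueness in lenses.

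For all $s\ge s_0$ we have $N>0$, and $\pa_\chi t>0$ when $\chi>0$. So we can return to the variables $(t,\chi)$, and $\pa_\chi r>0$ at fixed $t$. The shells therefore never cross, and they define a smooth Eulerian solution. The arrival time $\T$ is $C^1$ on $(0,\chi_1]$ with $\T'>0$. Also $\T(\l(s))=t(s,0)+O(e^{-s})$, which tends to $T:=\lim_{s\to\infty}t(s,0)$.

For $t\ge T$ the remaining shells are those with $\T(\chi)>t$. Their radii tend to zero as $\T(\chi)\downarrow t$, because $\T-t\ge\frac12\phi$ for $s\ge s_0$. The other shells make up the point mass, so that $M(\T(\chi))=\frac29\chi^3$.

\smallskip\noindent{\em Step 3: Proof of parts (b) and (c).} Let $(\Theta_\ast,N_\ast)$ be the limit of $(\Theta,N)$ in Proposition~\ref{P:CORE}, and let $w_\ast=N_\ast(0)-\Theta_\ast$. For $\gamma\le\frac56$ we have $(\Theta_\ast,N_\ast)=(\frac12\zeta^2,1)$ and $\zeta_T=\sqrt2$, and we set $\alpha=\frac76$ and $K=2^{-1/2}$. In all cases we define $(\tr,\tu)$ and $\rho_\infty$ by~\eqref{E:PROFILE} and~\eqref{E:RHOINF}. For $\gamma\le\frac56$, the substitution $\xi^2=\zeta^2/(2-\zeta^2)$ gives~\eqref{E:PENSTON} and $\rho_\infty=\frac1{14\pi}$. For $\gamma>\frac56$, part (c) follows from Proposition~\ref{P:PROFILE}, from $6\pi\tr(0)=N_\ast(0)^2$, and from~\eqref{E:STEADY}.

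With $\ell$ as in~\eqref{E:ELL}, the three statements on $\mu$ in Proposition~\ref{P:CORE} say that
\begin{equation}\label{E:SCALE}
\l(s)e^{-\frac23s}=\sqrt{\ve/\mu(s)}\;e^{-(2-\gamma)s}=(K+o(1))\,\ell(e^{-s}).
\end{equation}
For $\gamma<\frac56$ this defines $\ell_0$. In each case $\ell(\sigma\tau)/\ell(\tau)\to\sigma^\alpha$ as $\tau\to0$, locally uniformly in $\sigma>0$. At the point $(s,\zeta)$ of the inner region, equation~\eqref{E:H1} gives
\begin{equation}\label{E:TIME}
e^s(T-t)=\int_0^\infty e^{-\sigma}N(s+\sigma,0)\,d\sigma-\Theta(s,\zeta)\longrightarrow w_\ast(\zeta),
\end{equation}
uniformly on $[0,2]$.

Fix $\zeta_1<\zeta_T$. At fixed $\zeta\le\zeta_1$, the $s$-derivative of $t$ is $e^{-s}(N-b\Lambda\Theta)=e^{-s}(w_\ast+o(1))>0$. So for small $\tau$ the equation $T-t=\tau$ defines a continuous curve $s=s(\tau,\zeta)$, $0\le\zeta\le\zeta_1$, on which $\tau e^s\to w_\ast(\zeta)$. By~\eqref{E:PHYS} and~\eqref{E:SCALE}, along this curve the three quantities $r/\ell(\tau)$, $\tau^2\varrho$ and $\tau u/\ell(\tau)$ converge uniformly to the three expressions in~\eqref{E:PROFILE}. As $\zeta_1$ is arbitrary, this proves~\eqref{E:CONV}.

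By~\eqref{E:TIME}, for large $s$ the slice $t=T$ is a continuous curve $\zeta=\zeta(s)\to\zeta_T$. If $r=\ell(\tau)$ at a point of this curve, then $\tau e^s\to(K\zeta_T)^{1/\alpha}$ by~\eqref{E:SCALE}. The first limit in~\eqref{E:CONV2} now follows from~\eqref{E:PHYS}.

For the second limit we write $\T(\l(s))=t(s,0)+e^{-s}\T_s$. Here $\T_s$ is the arrival time of the label $1$ for the data $(\Theta(s),1+v(s))$ with $\ve=\mu(s)$. By Proposition~\ref{P:OUTER}, $\T_s$ has a limit $\T_\ast$. If $\gamma\le\frac56$, the data tend to those of~\eqref{E:PENSTONH} and $\mu\to0$, so $\T_\ast=\frac32$. If $\gamma>\frac56$, we use the continuity statement, and $|\T_\ast-\frac32|\le\frac1{10}$. Hence $\tau:=\T(\l(s))-T$ satisfies $\tau e^s\to\sigma_\ast:=\T_\ast-N_\ast(0)>0$. Since $M(T+\tau)=\frac29\l(s)^3$, relation~\eqref{E:SCALE} gives
\[
\frac{\tau^2}{\ell(\tau)^3}M(T+\tau)\to m_\infty:=\frac29K^3\sigma_\ast^{2-3\alpha}.
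\]
This number depends only on $\gamma$, and it equals $\frac29$ for $\gamma\le\frac56$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:ANCIENT}]
By Step 1 above, Proposition~\ref{P:ANCIENT} applies along any sequence $k\to0$, with $s_0$ fixed and $\mu(s_0)\asymp k$. Let $s_k$ be the time at which $\mu=\mu_\dagger$. We set $t_k=t(s_k,0)$ and $\tau_k=e^{-s_k}\asymp k^{1/\nu}$, and we replace $s$ by $s-s_k\le0$. By~\eqref{E:H1} and~\eqref{E:PHYS}, the rescaled time, radius, density and velocity in the statement of the theorem are
\[
\hat t=e^{-s}\Theta-\int_s^0e^{-s'}N(s',0)\,ds',\qquad \hat r=\sqrt{\frac\ve{k\mu}}\;e^{-(2-\gamma)s}\zeta,\qquad \frac{e^{2s}}{6\pi P},\qquad -\frac{2e^s\hat r}{3N}.
\]
Note that $\ve/k$ depends only on $\gamma$. These four functions converge in $C^1$, on compact subsets of $(-\infty,0]\times[0,2]$, to the same expressions formed with $U_\dagger$.

Consider the limit and fix $t<0$. Let $s(t)<0$ be the time at which $\hat t=t$ at the centre. For each $s\le s(t)$ the equation $\hat t=t$ prescribes a value of $\Theta$ in $[0,\frac{11}{10}]$, so it has exactly one solution $\zeta\in[0,2)$. For $s>s(t)$ it has none. As $s$ decreases from $s(t)$ to $-\infty$, the label $\chi$ and $\phi=e^{-s}$ both increase along this curve. So $\hat r$ increases from $0$ to $\infty$.

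Hence $(s,\zeta)$ are coordinates on all of $\{\hat t<0,\ \hat r\ge0\}$. By Lemma~\ref{L:REDUCTION}, $U_\dagger$ defines a classical solution $(\varrho_\dagger,u_\dagger)$ there with $k=1$. It does not depend on the cloud, and the asserted convergence follows.
\end{proof}

\end{document}
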